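\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
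\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\eps}{\varepsilon}

\title[Tameness in rank at least three]{Tameness of Riemannian locally symmetric spaces of rank at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete manifold locally isometric to an irreducible Riemannian symmetric space of noncompact type and rank at least three is topologically tame if and only if it has the homotopy type of a finite complex.
No Anosov, regularity or injectivity radius assumption is needed.
The main step is to show that, apart from two explicit families, these manifolds have a single end, whose fundamental group is that of the manifold.
\end{abstract}
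\maketitle

\section{Introduction}

Let $X$ be a Riemannian symmetric space of noncompact type and $\Gamma$ a torsion-free discrete group of isometries of~$X$.
The manifold $M=\Gamma\backslash X$ is called \emph{topologically tame} if it is homeomorphic to the interior of a compact manifold with boundary.
This forces $\Gamma$ to be of \emph{type~$F$}, i.e.\ to admit a finite classifying space.
For hyperbolic $3$-space the converse holds by Marden's conjecture, proved by Agol \cite{Agol} and Calegari--Gabai \cite{CG}.
In higher rank, tameness is classical for lattices (see \cite{BGS}).
In infinite volume it was obtained for Anosov subgroups by Guichard--Kassel--Wienhard \cite{GKW} and Kapovich--Leeb \cite{KL}, who compactify $M$ using a cocompact domain of discontinuity in a Satake-type compactification of~$X$.

In this paper we remove the Anosov assumption altogether when $X$ is irreducible of rank at least three.

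\begin{theorem}\label{thm:main}
Let $X$ be an irreducible Riemannian symmetric space of noncompact type and rank $\geq 3$, and let $\Gamma$ be any torsion-free discrete subgroup of $\Isom(X)$.
Then $\Gamma\backslash X$ is topologically tame if and only if $\Gamma$ is of type~$F$.
\end{theorem}

If $\Gamma$ has a nontrivial normal unipotent subgroup, then $M$ is a product with a line and a theorem of Guilbault \cite{Gui} applies.
For all other groups of infinite covolume, finitely generated or not, we determine the fundamental group at infinity of~$M$.

\begin{theorem}\label{thm:end}
In the setting of Theorem~\ref{thm:main}, suppose that $\Gamma$ is not a lattice and has no nontrivial normal unipotent subgroup (for instance, $\Gamma$ is Zariski-dense of infinite covolume).
Then $M=\Gamma\backslash X$ has one end, and its fundamental group at infinity is stable and maps isomorphically onto~$\Gamma$.

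If moreover $\Gamma$ is of type~$F$, then $M$ is diffeomorphic to the interior of a compact smooth manifold $\overline M$ whose boundary is connected and satisfies $\pi_1(\partial\overline M)\simeq\pi_1(\overline M)$ via the inclusion.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item Theorem~\ref{thm:main} applies to every torsion-free discrete subgroup that is word hyperbolic as an abstract group.
It also applies to the torsion-free relatively Anosov subgroups of \cite{KL2,ZZ}: their peripheral subgroups are finitely generated and virtually nilpotent (see \cite{CZZ}), so they are of type~$F$ by \cite{Dah}.
\item One cannot ask in general for a compactification as in \cite{GKW,KL}.
Indeed, by \cite{KL}, a uniformly regular subgroup with a saturated cocompact domain of discontinuity in the maximal Satake compactification is Anosov.
\item Theorem~\ref{thm:end} is false in rank two.
For a torsion-free uniform lattice $\Gamma$ of $\mathrm{SO}_0(2,q-1)\subset\mathrm{SO}_0(2,q)$, $q\geq3$, the manifold $M$ is a plane bundle over a closed manifold, and its fundamental group at infinity is an extension of $\Gamma$ by~$\ZZ$.
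This manifold is tame, however, and we do not know whether Theorem~\ref{thm:main} holds in rank two.
We also say nothing about rank one or reducible~$X$, cases that \cite{GKW,KL} do cover for Anosov groups.
\end{enumerate}
\end{remarks}

Theorem~\ref{thm:end} can be used to identify~$M$, as in the following example.

\begin{corollary}\label{cor:free}
In the setting of Theorem~\ref{thm:main}, if $\Gamma$ is a nonabelian free group of finite rank, then $\Gamma\backslash X$ is diffeomorphic to an open $1$-handlebody.
If $\Gamma$ is the fundamental group of a closed hyperbolic surface, then $\Gamma\backslash X$ is diffeomorphic to a vector bundle over that surface.
\end{corollary}

To prove Theorem~\ref{thm:end} we contract loops of $X$ while staying far from a $\Gamma$-orbit.
From a remote point of the thick part, most Weyl cones avoid the orbit, by decay of matrix coefficients.
This lets us push a loop into the Tits building, which is simply connected in rank $\geq3$.
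Random flats were used in a related way by Leuzinger--Young \cite{LY} to fill cycles in lattices, and spectral gap was used by Connell--McReynolds--Wang \cite{CMW} to bound the homological dimension of subgroups of infinite covolume.

In the thin part we use Poincar\'e duality, after showing that this part has no homology in codimension $\leq2$.
Here the essential input is the arithmeticity theorem of Benoist--Miquel \cite{BM}.
We also borrow the idea of expanding short elements from Kazhdan--Margulis \cite{KM} and Gelander \cite{Gel}, that of modeling the thin part on a complex of nilpotent subgroups from \cite{BGS,AN}, and poset arguments from Quillen \cite{Qui}.
Tameness then follows from Siebenmann's thesis \cite{Sie}.

\subsection*{Organization of the paper}
Section~\ref{sec:back} fixes notation and states the facts on Lie groups that we use.
Section~\ref{sec:thick} treats the thick part and Section~\ref{sec:thin} the thin part.
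They are combined in Section~\ref{sec:general}, where the results above are proved.
Appendix~\ref{sec:app} contains an algebraic statement needed in Section~\ref{sec:thin}.

\section{Background on Lie groups and their discrete subgroups}\label{sec:back}

Throughout, $X$ is irreducible, of dimension $n$ and rank $r\geq3$; in particular $n\geq9$.
We fix $o\in X$ and identify $\Isom(X)$ with the real algebraic group $\Aut(\g)\subset\mathrm{GL}(\g)$, where $\g$ is a simple Lie algebra.
Let $G$ be its identity component as a Lie group.

\subsection{Restricted roots and parabolic subgroups}
Let $\aaa$ be a Cartan subspace at~$o$, with closed Weyl chamber $\overline\aaa^+$, Weyl group $W$, simple restricted roots $\Delta$ and highest root~$\beta$.
We set $m_\alpha=\dim\g_\alpha$ and write $\alpha^\vee$ for coroots.
As in \cite{GKW}, for $\theta\subset\Delta$ we let $\uu_\theta$ be the sum of the positive root spaces whose root is not in the span of $\Delta\smallsetminus\theta$, and $P_\theta$ its normalizer.
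We put $\n=\uu_\Delta$.

A \emph{horospherical lattice} is a lattice in a conjugate of $\exp\uu_\theta$, for some $\theta\neq\emptyset$.
For $\theta\neq\emptyset$, the centralizer of $\uu_\theta$ in $\g$ is the module generated by $\g_\beta$ under the Levi subalgebra.
Thus
\begin{equation}\label{eq:centr}
\text{this centralizer lies in $\uu_\theta$ and has weights in $\beta-\NN(\Delta\smallsetminus\theta)$.}
\end{equation}

\subsection{Algebraic subgroups}
We write $H^\circ$, $\Rad(H)$ and $R_u(H)$ for the Zariski identity component, the solvable radical and the unipotent radical of an algebraic subgroup $H$ of $\Aut(\g)$.
Reductive groups need not be connected.

\begin{fact}[Mostow \cite{Mos}]\label{f:mostow}
A reductive subgroup $L$ is preserved by the Cartan involution at some point of~$X$, and the $L$-orbit $X(L)$ of this point is totally geodesic.
Any reductive subgroup of $L$ is preserved by the Cartan involution at some point of $X(L)$.
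\end{fact}

\begin{fact}[Borel--Tits \cite{BT}]\label{f:bt}
Let $H=D\ltimes R_u(H)$ be an algebraic subgroup of a reductive group~$L$.
There is a one-parameter subgroup $(a_t)$ of a split torus of $L$ such that, for all $h\in H$, the element $a_t^{-1}ha_t$ tends to the projection of $h$ to $D$ as $t\to+\infty$.
In particular, $H^\circ$ lies in a parabolic subgroup whose unipotent radical contains $R_u(H)$.
\end{fact}

\begin{fact}[Berndt--Olmos \cite{BO}]\label{f:bo}
Any proper totally geodesic submanifold of $X$ has codimension $\geq r$.
\end{fact}

\subsection{Discrete subgroups}
A discrete unipotent group is a lattice in its Zariski closure, and meets the center of this closure in a lattice \cite[Ch.\,II]{Rag}.
We also need the following three results.

\begin{fact}[{Auslander, see \cite[Th.\,8.24]{Rag}}]\label{f:aus}
If $\Lambda$ is discrete with Zariski closure~$H$, then the image of $\Lambda\cap H^\circ$ in $H^\circ/\Rad(H)$ is discrete.
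\end{fact}

\begin{fact}[Benoist--Miquel \cite{BM}]\label{f:bm}
A Zariski-dense discrete subgroup of $G$ containing a horospherical lattice is a lattice in~$G$.
\end{fact}

\begin{fact}[see \cite{Oh}]\label{f:decay}
There are $C,\lambda>0$ with the following property.
In any unitary representation $\pi$ of $G$ without nonzero invariant vectors, any two vectors $f,f'$ fixed by the stabilizer of $o$ satisfy
$|\langle\pi(e^v)f,f'\rangle|\leq Ce^{-\lambda\|v\|}\|f\|\,\|f'\|$ for all $v\in\aaa$.
\end{fact}

\subsection{Thick and thin parts}
The Cartan involution $\sigma_x$ at $x\in X$ and the Killing form $\kappa$ define a Euclidean norm on~$\g$, hence a Hilbert--Schmidt norm $\|\cdot\|_x$ on $\End(\g)$.
We view $\g$ inside $\End(\g)$ via $\mathrm{ad}$.
Along a geodesic, $\|A\|_x^2$ is a sum of real exponentials with positive coefficients.
It is therefore convex, and its logarithm is Lipschitz, uniformly in $A\neq0$.
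We set $|\gamma|_x=\|\gamma-1\|_x$, and fix $\eps_0\in(0,1)$ such that:
\begin{itemize}
\item[(Z1)] if $|\gamma|_x,|\gamma'|_x<\eps_0$, then $|[\gamma,\gamma']|_x\leq(2\eps_0)^{-1}|\gamma|_x|\gamma'|_x$;
\item[(Z2)] in any discrete subgroup of~$G$, the elements with $|\gamma|_x<\eps_0$ are simultaneously triangularizable over~$\CC$;
\item[(Z3)] no root of unity $\neq1$ of degree $\leq\dim\g$ over $\mathbf Q$ is a quotient of two complex numbers within $\eps_0$ of~$1$.
\end{itemize}
Property (Z2) follows from the Zassenhaus lemma \cite[Th.\,8.16]{Rag} and Lie's theorem.

Given a torsion-free discrete group $\Gamma$ and $M=\Gamma\backslash X$, we put
\[ \ell(x)=\min\bigl(1,\min_{\gamma\in\Gamma\smallsetminus\{1\}}|\gamma|_x\bigr). \]
This positive function descends to~$M$, and $\log\ell$ is Lipschitz.
The \emph{thin part} is $T_\eps=\{\ell<\eps\}\subset M$.
Finally, we set
\[ X_R=\{x\in X\mid d(x,\Gamma o)>R\},\qquad M_R=\Gamma\backslash X_R. \]
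The sets $M_R$ form a basis of neighborhoods of infinity in~$M$.

\section{Contracting loops: the case of the thick part}\label{sec:thick}

In this section $\Gamma\subset G$ is torsion-free, discrete and of infinite covolume.
We prove the following.

\begin{proposition}\label{prop:thick}
For any $R>0$ there is an open set $\Omega\subset M_R$ such that:
\begin{enumerate}
\item $\{\ell\geq\delta\}\smallsetminus\Omega$ is compact for every $\delta>0$;
\item the preimage $\widetilde\Omega$ of $\Omega$ in $X$ lies in a single component of $X_R$, and every loop in $\widetilde\Omega$ is contractible in~$X_R$.
\end{enumerate}
\end{proposition}

\subsection{Random Weyl cones}
Let $\F=G/P_\Delta$ be the set of chambers of the Tits building, and $\nu_x$ the probability measure on $\F$ invariant under the stabilizer of~$x$.
There is $C_0$ such that $\nu_x\leq C_0\nu_y$ whenever $d(x,y)\leq1$.
For $c\in\F$ and $v\in\overline\aaa^+$ we set $p(x,c,v)=ge^vo$, where $g\in G$ satisfies $go=x$ and $gP_\Delta=c$.
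As $v$ varies, this point sweeps out the Weyl cone $V(x,c)$.
Asymptotic rays do not move apart, so $d(p(x,c,v),p(y,c,v))\leq d(x,y)$.

\begin{lemma}\label{lem:shadow}
For any $R,\delta>0$ there is $C$ such that, whenever $\ell(x)\geq\delta$ and $t\geq0$,
\[ \nu_x\bigl\{c\mid d(p(x,c,v),\Gamma o)\leq R\text{ for some $v$ with }\|v\|\geq t\bigr\}\leq Ce^{-\lambda t/2}. \]
\end{lemma}

\begin{proof}
The representation $\pi$ of $G$ on $L^2(\Gamma\backslash G)$ has no nonzero invariant vector.
Let $f$ be the indicator function of the compact set $\{\Gamma g\mid d(go,\Gamma o)\leq R+2\}$, and let
\[ f_x(\Gamma g)=\#\{\gamma\in\Gamma\mid d(\gamma go,x)\leq1\}. \]
The integral of $f_x$ is the volume of a unit ball.
Its supremum is at most the number of $\gamma$ with $d(x,\gamma x)\leq2$, which is bounded in terms of $\delta$ by a packing argument in~$G$.
Hence $\|f_x\|$ is bounded in terms of~$\delta$.
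Unfolding gives
\begin{align*}
\langle\pi(e^v)f,f_x\rangle&=\int_{B(x,1)}\nu_y\{c\mid d(p(y,c,v),\Gamma o)\leq R+2\}\,dy\\
&\geq C_0^{-1}\,\mathrm{vol}\,B(x,1)\ \nu_x\{c\mid d(p(x,c,v),\Gamma o)\leq R+1\}.
\end{align*}
We apply Fact~\ref{f:decay} and sum over those $v$ with $\|v\|\geq t-1$ in a uniformly discrete $1$-dense subset of $\overline\aaa^+$.
\end{proof}

Call a chamber $c$ \emph{escaping} if $d(\cdot,\Gamma o)$ is a proper function on $V(o,c)$.
By Lemma~\ref{lem:shadow}, the set $\E$ of escaping chambers is conull.
Two opposite chambers $c,c'$ span an apartment $A(c,c')$.
When $(c,c')$ has law $\nu_x\otimes\nu_x$, each of the $|W|$ chambers of $A(c,c')$ has law $\nu_x$, by equivariance.
By Fubini's theorem, the set
\[ \E'=\{c\in\E\mid\text{all chambers of $A(c,c')$ lie in $\E$, for almost every }c'\} \]
is therefore conull as well.

\begin{lemma}\label{lem:building}
Finitely many chambers of $\E'$ always lie in a connected finite union $\Sigma$ of escaping chambers, in which every edge loop of the given chambers is contractible.
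\end{lemma}

\begin{proof}
Choose $c'$ opposite to all the given chambers $c_j$, such that $\Sigma=\bigcup_jA(c_j,c')$ consists of escaping chambers.
Let $\xi$ be an interior point of~$c'$.
The antipodes of $\xi$ are interior points of chambers, which have dimension $r-1\geq2$.
An edge loop thus contains no antipode of~$\xi$, and contracts to $\xi$ along Tits geodesics.
These stay in $\Sigma$ because apartments are convex.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:thick}}
Fix $\eta>0$ with $(1+C_0)|W|\eta<1$.
Call a chamber $c$ \emph{$x$-good} if $c\in\E'$ and $V(x,c)\subset X_{R+1}$.
If $x\in X_{R+1+t}$, then $V(x,c)$ can leave $X_{R+1}$ only at distance $\geq t$ from~$x$.
By Lemma~\ref{lem:shadow}, for each $\delta>0$ there is thus $R(\delta)>R+1$ such that the $x$-good chambers have $\nu_x$-measure $>1-\eta$ for all $x\in\{\ell>\delta\}\cap X_{R(\delta)}$.
The set
\[ \Omega=\bigcup_{\delta>0}\{\ell>\delta\}\cap M_{R(\delta)} \]
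satisfies~(1).

Consider a loop in $\widetilde\Omega$, and cut it into arcs of diameter $\leq1$ at points $x_j$, indexed cyclically.
Call a pair $(c,c')$ $x$-good if $c,c'$ are opposite and all chambers of $A(c,c')$ are $x$-good.
The pairs that are not $x_j$-good have measure $<|W|\eta$ for $\nu_{x_j}\otimes\nu_{x_j}$.
Hence there is $c_j$ such that
\[ \nu_{x_j}\{c'\mid(c_j,c')\text{ is not $x_j$-good}\}\leq|W|\eta. \]
By our choice of~$\eta$, there is then $c_j'$ such that $(c_j,c_j')$ is $x_j$-good and $(c_{j+1},c_j')$ is $x_{j+1}$-good.
Let $\xi_j$ be a vertex of~$c_j'$.

We now define a loop $s\mapsto(x(s),\xi(s))$ of points and directions.
While $x(s)$ runs along the arc from $x_j$ to $x_{j+1}$, we keep $\xi(s)=\xi_j$.
At $x_j$ we pause, and let $\xi(s)$ follow an edge path from $\xi_{j-1}$ to $\xi_j$ in $A(c_j,c_{j-1}')\cup A(c_j,c_j')$.
Write $\rho_{x,\xi}$ for the ray from $x$ to~$\xi$.
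Each ray $\rho_{x(s),\xi(s)}$ stays within distance $1$ of a ray in an $x_j$-good cone, hence lies in~$X_R$.
So for any $t$ our loop is homotopic in $X_R$ to $s\mapsto\rho_{x(s),\xi(s)}(t)$.

By Lemma~\ref{lem:building}, the loop $\xi(s)$ contracts in a finite union $\Sigma$ of escaping chambers.
Let $D=\max_sd(o,x(s))$, and take $t$ so large that $\rho_{o,\xi}(t)\in X_{R+D}$ for all $\xi\in\Sigma$.
The segments from $\rho_{x(s),\xi(s)}(t)$ to $\rho_{o,\xi(s)}(t)$ have length $\leq D$, so they lie in $X_R$.
The loop $s\mapsto\rho_{o,\xi(s)}(t)$ contracts in $\{\rho_{o,\xi}(t)\mid\xi\in\Sigma\}\subset X_R$.
Hence the original loop is contractible in~$X_R$.

Similarly, given $x,x'\in\widetilde\Omega$, we follow a ray in an $x$-good cone and a ray in an $x'$-good cone.
The connectedness of $\Sigma$ in Lemma~\ref{lem:building} then yields a path from $x$ to $x'$ in~$X_R$.
\qed

\section{Topology of the thin part}\label{sec:thin}

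In this section $\Gamma\subset G$ is torsion-free and discrete, and $0<\eps\leq\eps_0$.
We establish two properties of $T_\eps$.

\begin{proposition}\label{prop:paths}
There is $\delta\in(0,\eps/2)$ such that any path in $T_\eps$ with endpoints in $\{\ell\geq\eps/2\}$ is homotopic in $T_\eps$, with fixed endpoints, to a path in $\{\ell\geq\delta\}$.
\end{proposition}

\begin{proposition}\label{prop:homology}
If $\Gamma$ contains no horospherical lattice, then $H_j(T_\eps;\LL)=0$ for all $j\geq n-2$ and all local systems $\LL$ on~$T_\eps$.
\end{proposition}

\subsection{Pushing paths out of the thin part}

\begin{lemma}\label{lem:flow}
Let $Z\in\g$ be nonzero.
On the complement in $X$ of a closed submanifold of codimension $\geq3$ (possibly empty) there is a continuous semiflow along which $\|Z\|_x$ tends to infinity and $\|Z'\|_x$ is nondecreasing for every $Z'\in\g$ commuting with~$Z$.
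\end{lemma}

\begin{proof}
Suppose that $Z$ is semisimple.
Its centralizer $L$ is reductive, and $X(L)$ has codimension $\geq3$ by Fact~\ref{f:bo}.
We flow away from $X(L)$ along normal geodesics.
Such a geodesic, issued from $y\in X(L)$, is generated by an element $q\in\g$ orthogonal to the Lie algebra $\lf$ of~$L$.
For $Z'\in\lf$, the derivative of $\|Z'\|^2$ at $y$ is a multiple of $\kappa(q,[Z',\sigma_yZ'])=0$.
By convexity, $\|Z'\|$ is nondecreasing.
As $[q,Z]\neq0$, the function $\|Z\|^2$ is not constant, so it tends to infinity.

Suppose now that $Z$ has a nonzero nilpotent part~$Z_n$.
The Jacobson--Morozov theorem provides $\xi\in\partial_\infty X$ whose stabilizer has a Lie algebra containing the centralizer of $Z_n$, and a nilradical containing~$Z_n$.
We flow away from $\xi$ along geodesics.
If $Z'$ commutes with~$Z$, then it commutes with $Z_n$; so $\|Z'\|$ is bounded towards~$\xi$, hence nondecreasing along the flow.
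The generator of a geodesic asymptotic to $\xi$ does not commute with $Z_n$, hence not with~$Z$, and so $\|Z\|$ tends to infinity.
\end{proof}

\begin{lemma}\label{lem:local}
There are $D,D',\delta_1>0$ such that for all $0<m\leq\delta_1$:
\begin{enumerate}
\item any point of $X$ with $\ell\geq m$ is within distance $D$ of a point with $\ell\geq3m$;
\item any two points with $\ell\geq3m$ at distance $\leq2D+1$ are joined by a path of diameter $\leq D'$ on which $\ell\geq2m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $m_i\to0$ and conjugates $\Gamma_i$ of $\Gamma$ whose functions $\ell_i$ satisfy $\ell_i(o)\geq m_i$.
The sets $\{(\gamma-1)/m_i\mid\gamma\in\Gamma_i\}$ are uniformly separated on bounded subsets of $\End(\g)$, for large~$i$.
After extraction they converge to $\{0\}\cup\mathcal Z$, where $\mathcal Z\subset\g\smallsetminus\{0\}$ is closed and discrete in~$\g$.
By (Z1), the commutator of two elements of $\Gamma_i$ of size $O(m_i)$ has size $O(m_i^2)$, so it is eventually trivial.
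Thus the elements of $\mathcal Z$ commute.
Moreover $\ell_i/m_i$ converges locally uniformly to $\ell_\infty=\min_{Z\in\mathcal Z}\|Z\|$, with values in $(0,\infty]$.

We claim that $\{\ell_\infty>t\}$ is nonempty and path-connected for every~$t$.
Take any path in $X$ with endpoints in this set.
Only finitely many $Z\in\mathcal Z$ have norm $\leq t$ somewhere on it.
Choose one of them, perturb the path off the submanifold of Lemma~\ref{lem:flow}, and flow until $\|Z\|>t$ along the whole path.
No new element of $\mathcal Z$ becomes of norm $\leq t$, and the endpoints move within $\{\ell_\infty>t\}$.
Induction gives connectedness.
The same argument applied to a point gives nonemptiness.

If (1) failed for $(D,\delta_1)=(i,1/i)$ and all~$i$, then moving the offending points to $o$ would contradict the claim for $t=3$.
Once $D$ is fixed, (2) follows in the same way from the claim for $t=2$.
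\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Choose $\delta\leq\min(\delta_1,\eps/6)$ so small that $\ell<\eps$ on every ball of radius $D+D'+1$ centered at a point with $\ell<3\delta$.
Lift the path to~$X$, and suppose that the minimum $m$ of $\ell$ on it is $<\delta$.
Cut it into arcs of diameter $\leq1$ at points~$x_j$.
Put $y_j=x_j$ if $\ell(x_j)\geq3m$, as is the case at the endpoints; otherwise let $y_j$ be given by Lemma~\ref{lem:local}.(1).
Keep the arcs on which $\ell\geq3m$, and replace every other arc by a path from $y_j$ to $y_{j+1}$ given by Lemma~\ref{lem:local}.(2).
Each replacement, together with the segments $[x_j,y_j]$ and $[x_{j+1},y_{j+1}]$, takes place in a ball on which $\ell<\eps$.
The new path is therefore homotopic to the old one in $T_\eps$, and has $\ell\geq2m$.
We iterate finitely many times.
\end{proof}

\subsection{The nerve}
Let $s(\gamma)^2=\sum_i|z_i-1|^2$, where the $z_i$ are the eigenvalues of~$\gamma$ on~$\g$.
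By Schur's inequality $s(\gamma)\leq|\gamma|_x$, with equality when $\gamma$ is a normal operator at~$x$.
\emph{Triangularizable} will mean simultaneously triangularizable over~$\CC$.

\begin{lemma}\label{lem:simult}
Let $L$ be a reductive subgroup and $F\subset L$ a finite triangularizable set with $s<\eps$ on~$F$.
Then there is $y\in X(L)$ with $|\gamma|_y<\eps$ for all $\gamma\in F$.
\end{lemma}

\begin{proof}
Write the algebraic group generated by $F$ as $D\ltimes R_u$.
The group $D$ is reductive and triangularizable, hence commutative.
By Fact~\ref{f:mostow} it is stable under transposition at some $y_0\in X(L)$, so its elements are normal at~$y_0$.
With $(a_t)$ as in Fact~\ref{f:bt}, we get $|\gamma|_{a_ty_0}=|a_t^{-1}\gamma a_t|_{y_0}\to s(\gamma)$.
\end{proof}

Let $S=\{\gamma\in\Gamma\smallsetminus\{1\}\mid s(\gamma)<\eps\}$.
The preimage of $T_\eps$ in $X$ is the union of the open convex sets $\{x\mid|\gamma|_x<\eps\}$ for $\gamma\in S$.
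By (Z2) and Lemma~\ref{lem:simult}, the nerve $\N$ of this cover is the complex of finite triangularizable subsets of~$S$.

Let $\PP$ be the poset of unital associative subalgebras of $\End(\g)$ generated by simplices of~$\N$.
Mapping a simplex to the algebra it generates, the preimage of $\PP_{\leq\A}$ is the full simplex on $S\cap\A$, which is contractible.
By Quillen's fiber theorem \cite[Prop.\,1.6]{Qui}, this map $\N\to\PP$ is a homotopy equivalence.

We say that two spaces with a group action are \emph{equivalent} if they are joined by a chain of equivariant maps that are weak homotopy equivalences.
Equivalent spaces have weakly equivalent Borel constructions.
A union of open convex sets, indexed equivariantly, is equivalent to its nerve, through the homotopy colimit of the finite intersections.
Thus $T_\eps$ is weakly equivalent to the Borel construction of $\Gamma$ acting on~$\PP$.

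Fix $\A\in\PP$, generated by a simplex~$F_0$.
Let $\Lambda$ be its normalizer in~$\Gamma$, and $H$ the Zariski closure of~$\Lambda$.
Let $Y$ be the symmetric space of the semisimple group $H^\circ/\Rad(H)$.

\begin{lemma}\label{lem:link}
The $\Lambda$-space $\PP_{>\A}$ is equivalent to an invariant open subset of~$Y$.
\end{lemma}

\begin{proof}
Let $S'=(S\cap\Lambda)\smallsetminus\A$, and let $\N'$ be the full subcomplex of $\N$ on~$S'$.

We first check that $F\cup F_0$ is triangularizable for each simplex $F$ of~$\N'$.
If $J$ is the radical of $\A_\CC$, then $F$ preserves the filtration $(J^k\g_\CC)_k$.
Each graded piece is a direct sum of weight spaces on which $\A$ acts by scalars, and $F$ permutes these spaces.
An element permuting $k\geq2$ of them cyclically would have two eigenvalues with quotient $e^{2\pi i/k}$, contradicting (Z3).
So $F$ preserves each weight space, and we triangularize $F$ on each.

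Sending $F$ to the algebra generated by $F\cup F_0$ thus defines a map $\N'\to\PP_{>\A}$.
The preimage of the set of elements $\leq\A'$ is the full simplex on $S'\cap\A'$.
To see that it is nonempty, take $\gamma_0\in(S\cap\A')\smallsetminus\A$ and a point $x$ at which all elements of $F_0\cup\{\gamma_0\}$ have size $<\eps$.
If $\gamma_i$ does not normalize~$\A$, there is $\gamma\in F_0$ with $\gamma_{i+1}:=[\gamma_i,\gamma]\notin\A$.
By (Z1) we have $|\gamma_{i+1}|_x\leq|\gamma_i|_x/2$, and so $\gamma_{i+1}\in(S\cap\A')\smallsetminus\A$.
As $\Gamma$ is discrete, this process stops, at an element of $S'\cap\A'$.
By Quillen's theorem, $\N'$ is equivalent to $\PP_{>\A}$.

Now write $H=L\ltimes R_u(H)$, and let $\gamma\mapsto\bar\gamma$ be the projection to~$L$.
For $\gamma\in S'$ consider the open convex set
\[ C_\gamma=\{y\in X(L)\mid|\bar\gamma|_y<\eps\}. \]
The nerve of these sets is~$\N'$.
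Indeed, by Fact~\ref{f:bt} we have $a_t^{-1}\gamma a_t\to\bar\gamma$ on~$H$.
If $y\in\bigcap_{\gamma\in F}C_\gamma$, then $|\gamma|_{a_ty}<\eps$ on $F$ for large~$t$, so $F$ is a simplex.
Conversely, if $F$ is a simplex, then $\bar F$ is triangularizable with the same eigenvalues, and Lemma~\ref{lem:simult} applies to it.

Finally, $X(L)$ is the product of $Y$ and of a Euclidean factor, on which the split central torus of $L^\circ$ acts transitively.
For $\gamma\in S'$, conjugation by $\bar\gamma$ acts on this torus by an integral matrix of finite order, whose eigenvalues are eigenvalues of~$\gamma$.
By (Z3) this action is trivial.
Hence $C_\gamma$ is the preimage of an open convex subset of~$Y$, and the union of these subsets is equivalent to~$\N'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:homology}}
We filter $\PP$ by the subposets of algebras of dimension $\geq k$.
Each stage is obtained from the next by coning off $\PP_{>\A}$ for all $\A$ of dimension~$k$.
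It thus suffices to show, for each $\A$ and each $\Lambda$-module $\LL$, that the equivariant homology of the pair $(\PP_{\geq\A},\PP_{>\A})$ vanishes in degrees $j\geq n-2$.
Since $\PP_{\geq\A}$ and $Y$ are contractible, Lemma~\ref{lem:link} identifies this homology with $H_j^\Lambda(Y,O;\LL)$ for an invariant open set $O\subset Y$.

By Fact~\ref{f:aus}, the group $\Lambda$ acts on $Y$ through a discrete group of isometries, with point stabilizers commensurable to $\Lambda\cap\Rad(H)$.
These stabilizers are torsion-free and virtually polycyclic, so their cohomological dimension is the Hirsch length $h$ of $\Lambda\cap\Rad(H)$.
Exhaust $O$ by invariant subcomplexes of finer and finer invariant triangulations of~$Y$.
The equivariant homology spectral sequence then gives
\[ H_j^\Lambda(Y,O;\LL)=0\quad\text{for }j>\dim Y+h. \]
The set $S\cap\A$ generates a nontrivial solvable normal subgroup of~$\Lambda$, so $\Lambda$ is not Zariski-dense.
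Proposition~\ref{prop:app} below gives $\dim Y+h\leq n-3$.
\qed

\section{Contracting loops and tameness: the general case}\label{sec:general}

\subsection{Loops far from an orbit}

\begin{proposition}\label{prop:loops}
Let $\Gamma\subset\Isom(X)$ be torsion-free, discrete, of infinite covolume, and without horospherical lattices.
For any $R>0$ there is $R'>R$ such that $X_{R'}$ lies in a single component of $X_R$ and every loop in $X_{R'}$ is contractible in~$X_R$.
\end{proposition}

\begin{proof}
The statement is unchanged on passing to a subgroup of finite index, so we assume $\Gamma\subset G$.
Then $M$ is oriented.
Choose $\eps\leq\eps_0$ with $T:=T_\eps\subset M_R$.
Let $\Omega$ and $\delta$ be given by Propositions \ref{prop:thick} and~\ref{prop:paths}.
Let $B$ be the closed $1$-neighborhood of $M\smallsetminus\Omega$.
Since $\log\ell$ is Lipschitz, $B\cap\{\ell\geq t\}$ is compact for all $t>0$.

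\smallskip\noindent\emph{Step 1.
There is $R_1>R$ such that $M_{R_1}\cap\{\ell\geq\eps/2\}\subset\Omega$, and such that any path in $T\cap M_{R_1}$ with endpoints in $\{\ell\geq\eps/2\}$ is homotopic in $T$, with fixed endpoints, to a path in~$\Omega$.}

For $x\in T$, let $\LL_x$ be the real vector space with basis the homotopy classes of paths in $T$ from $x$ to $T\cap\Omega$, the final endpoint being free to move in $T\cap\Omega$.
These spaces form a local system $\LL$ on~$T$.
Constant paths define a flat section $\varphi$ of $\LL$ over $T\cap\Omega$.
A path $c$ in $T$ with endpoints in $\Omega$ is homotopic into $T\cap\Omega$, with fixed endpoints, if and only if it transports $\varphi(c(0))$ to $\varphi(c(1))$.

We use $\LL$-valued differential forms, locally with values in finite-dimensional subspaces.
Let $\psi$ be a smooth function supported in $\Omega$ and equal to $1$ outside~$B$.
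Then $\omega=d(\psi\varphi)$ is a closed $1$-form on $T$ supported in~$B$.
For a path $c$ with endpoints outside~$B$, the condition above reads $\int_c\omega=0$.

Let $\tau$ be a smooth function equal to $1$ on $\{\ell\leq\delta/4\}$ and supported in $\{\ell\leq\delta/2\}$.
The closed $2$-form $d(\tau\omega)=d\tau\wedge\omega$ has compact support in $T_\delta$.
By Poincar\'e duality and Proposition~\ref{prop:homology},
\[ H^2_c(T_\delta;\LL)\simeq H_{n-2}(T_\delta;\LL)=0. \]
Hence $d(\tau\omega)=d\omega'$ with $\omega'$ compactly supported in $T_\delta$.
The form $\omega''=\tau\omega-\omega'$ on $T$ is closed and vanishes on $\{\ell\geq\delta\}$.
It agrees with $\omega$ outside the compact set $(B\cap\{\ell\geq\delta/4\})\cup\mathrm{supp}\,\omega'$.
Choose $R_1>R$ so that $M_{R_1}$ misses this set.
A path $c$ as in the statement has its endpoints outside~$B$, and by Proposition~\ref{prop:paths} it is homotopic in $T$ to a path $c'$ in $\{\ell\geq\delta\}$.
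Therefore $\int_c\omega=\int_c\omega''=\int_{c'}\omega''=0$.

\smallskip\noindent\emph{Step 2.
There is $R'>R_1$ such that every point of $M_{R'}$ is joined in $M_{R_1}$ to a point with $\ell\geq\eps$.}

Only finitely many components of $M_{R_1}$ meet $M_{R_1+1}$, so for large $R'$ the set $M_{R'}$ meets only unbounded ones.
Suppose that an unbounded component $E$ is contained in~$T$.
Let $f$ be a smooth function on $M$, supported in $E$ and equal to $1$ on $E\cap M_{R_1+1}$.
Then $df$ has compact support in~$T$.
As $H^1_c(T;\RR)\simeq H_{n-1}(T;\RR)=0$, we have $df=df'$ with $f'$ compactly supported in~$T$.
So $f-f'$ is constant on~$M$.
But it equals $0$ at the image of $o$ and $1$ far out in~$E$, a contradiction.

\smallskip\noindent\emph{Step 3.}
By Steps 1 and~2, every point of $X_{R'}$ is joined in $X_R$ to $\widetilde\Omega$.
With Proposition~\ref{prop:thick}.(2), this gives the first assertion.
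By Step~2, any loop in $X_{R'}$ is homotopic in $X_{R_1}$ to a loop based at a point with $\ell\geq\eps$.
Finitely many maximal arcs of this loop on which $\ell<3\eps/4$ cover the part where $\ell\leq\eps/2$, and the rest of the loop lies in $\widetilde\Omega$.
Step~1 pushes each of these arcs into $\widetilde\Omega$ within~$X_R$.
We conclude by Proposition~\ref{prop:thick}.(2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:end}}
The following lemma shows that Proposition~\ref{prop:loops} applies.

\begin{lemma}\label{lem:tricho}
A discrete subgroup $\Gamma$ of $\Isom(X)$ containing a horospherical lattice either is a lattice or has a nontrivial normal unipotent subgroup.
\end{lemma}

\begin{proof}
The Zariski closure $H$ of $\Gamma$ contains a horospherical group $U=\exp\uu$ in which $\Gamma\cap U$ is a lattice.
By Fact~\ref{f:bm} we may assume that its Lie algebra $\h$ is not~$\g$.
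For any Cartan involution $\sigma$, the subalgebras $\uu$ and $\sigma\uu$ generate~$\g$; so by Fact~\ref{f:mostow} the group $H$ is not reductive.
The unipotent group $U$ fixes a nonzero vector in the Lie algebra of $R_u(H)$, and this vector lies in $\uu$ by~\eqref{eq:centr}.
Thus $U\cap\Rad(H)=U\cap R_u(H)$ is nontrivial.
By Fact~\ref{f:aus}, the image of $\Gamma\cap U$ modulo this subgroup is discrete, so $\Gamma$ meets this subgroup in a lattice.
Hence $\Gamma\cap R_u(H)$ is nontrivial.
\end{proof}

By Proposition~\ref{prop:loops}, the noncompact manifold $M$ has one end.
Choose $R_k\to\infty$ such that each pair $(R_k,R_{k+1})$ is as in that proposition, and choose base points in $M_{R_{k+2}}$ along a proper ray.
Let $I_k$ be the image of $\pi_1(M_{R_{k+1}})$ in $\pi_1(M_{R_k})$.
The map $I_k\to\Gamma$ is injective because loops in $X_{R_{k+1}}$ contract in $X_{R_k}$.
It is surjective because $X_{R_{k+2}}$ lies in one component of $X_{R_{k+1}}$.
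The maps $I_{k+1}\to I_k$ are therefore isomorphisms, which means that the fundamental group at infinity is stable and equal to~$\Gamma$.

Suppose now that $\Gamma$ is of type~$F$.
We use the following result of Siebenmann \cite{Sie}.
A one-ended smooth open manifold of dimension $\geq6$ whose fundamental group at infinity $\pi$ is stable and finitely presented has arbitrarily small neighborhoods of infinity $N$ that are connected submanifolds with compact boundary and satisfy $\pi\simeq\pi_1(N)$.
If these have the homotopy type of finite complexes, then the manifold is the interior of a compact smooth manifold.

In our case the preimage $\widetilde N$ of $N$ in $X$ is the universal cover of~$N$.
For a triangulation of $(M,N)$, consider the exact sequence of free $\ZZ\Gamma$-complexes
\[ 0\longrightarrow C_*(\widetilde N)\longrightarrow C_*(X)\longrightarrow C_*(X,\widetilde N)\longrightarrow0. \]
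The last one is finitely generated, and the middle one is homotopy equivalent to a finitely generated free complex.
The same then holds for the first, and $N$ has finite homotopy type by Wall's theorem \cite{Wall}.
So $M$ is the interior of a compact smooth manifold.
Its boundary is connected, and its fundamental group is the fundamental group at infinity.
\qed

\subsection{Topological tameness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A compact manifold has the homotopy type of a finite complex \cite{West}, so tameness implies type~$F$.
Conversely, let $\Gamma$ be of type~$F$.
Lattices are covered by \cite[Th.\,13.1]{BGS}.
By Theorem~\ref{thm:end} we may thus assume that $\Gamma$ has a nontrivial normal unipotent subgroup.

Let $\vv$ be the Lie algebra of the Zariski closure of this subgroup; we may assume $\vv\subset\n$.
Let $w\in\bigwedge^k\g$ span $\bigwedge^k\vv$, where $k=\dim\vv$.
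Since $\Gamma$ normalizes a lattice of $\exp\vv$, it preserves $w$ up to sign.
So $f(x)=\log\|w\|_x$ is a smooth function on~$M$.
Any $x\in X$ is of the form $go$ with $g\in\exp\aaa\exp\n$, and then $g^{-1}w\in\bigwedge^k\n$.
A fixed interior vector $v$ of $\overline\aaa^+$ has only positive eigenvalues on $\bigwedge^k\n$, so $f$ decreases at a uniform rate along $t\mapsto ge^{tv}o$.
Thus $\|\nabla f\|$ is bounded away from zero.
The vector field $\nabla f/\|\nabla f\|^2$ is then complete, and $M\simeq f^{-1}(0)\times\RR$.

If $f^{-1}(0)$ is compact, we are done.
Otherwise we apply \cite[Th.\,1.1]{Gui}: the product with $\RR$ of an open manifold of dimension $\geq5$ and finite homotopy type is topologically tame.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
The group $\Gamma$ has no nontrivial normal nilpotent subgroup, and is not a lattice since it lacks property~(T).
Let $\overline M$ be given by Theorem~\ref{thm:end}.
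As $n\geq9$, we may embed a finite graph, or the surface, in $M$ by a homotopy equivalence.
By general position, excision and duality, the complement in $\overline M$ of an open regular neighborhood of the image is an $h$-cobordism with fundamental group~$\Gamma$.
The Whitehead group of $\Gamma$ vanishes \cite{Wald}, so this cobordism is a product.
\end{proof}

\appendix
\section{Discrete subgroups of codimension at most two}\label{sec:app}

\begin{proposition}\label{prop:app}
Let $\Lambda\subset G$ be discrete and not Zariski-dense, with Zariski closure~$H$.
Let $Y$ be the symmetric space of $H^\circ/\Rad(H)$ and $h$ the Hirsch length of $\Lambda\cap\Rad(H)$.
If $\dim Y+h\geq n-2$, then $\Lambda$ contains a horospherical lattice.
\end{proposition}

The rest of the appendix is the proof.
Passing to finite index, we assume $H=H^\circ$.

\subsection{A subgroup with large orbits}
Let $H_0$ be the Zariski identity component of the Zariski closure of $\Lambda\cap\Rad(H)$.
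It is normal in~$H$.
Put $\Lambda_0=\Lambda\cap H_0$ and $V'=R_u(H_0)$.
Let $H'$ be the product of $H_0$ with a semisimple Levi subgroup of~$H$, so that $R_u(H')=V'$.
Let $\aaa'$ be the Lie algebra of a maximal split torus of~$H'$, and $\n'$ that of a maximal unipotent subgroup of $H'$ normalized by it.

The group $\Lambda_0$ acts properly on the quotient of $H_0$ by a maximal compact subgroup, a contractible manifold of dimension $\dim\aaa'+\dim\n'-\dim Y$.
Hence
\begin{equation}\label{eq:dim}
n-2\leq\dim Y+h\leq\dim\aaa'+\dim\n',
\end{equation}
with equality on the right only if $\Lambda_0$ is cocompact in~$H_0$.
If $H'$ were reductive, then $X(H')$ would be a proper totally geodesic submanifold of dimension $\geq n-2$, contradicting Fact~\ref{f:bo}.
So the Lie algebra $\vv'$ of $V'$ is nonzero.
By Fact~\ref{f:bt}, after conjugation there is $\theta\neq\emptyset$ with
\[ H'\subset P_\theta,\qquad\aaa'\subset\aaa,\qquad\n'\subset\n,\qquad\vv'=\n'\cap\uu_\theta. \]

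Let $V=\exp\vv$ be the Zariski closure of $\Lambda\cap V'$.
It is normal in~$H$.
Since $[\Lambda,\Lambda_0]\subset\Lambda\cap V'$, the group $H$ acts trivially on $\vv'/\vv$.
Since $\Lambda$ normalizes a lattice of~$V$, the group $H$ acts on $\vv$ with determinant $\pm1$.
So $\aaa'$ has trace zero on~$\vv'$, and therefore lies in the kernel of a nonempty sum $\chi$ of positive roots.

As $n=\dim\aaa+\dim\n$, it follows from \eqref{eq:dim} that $\n'$ has codimension $\leq1$ in~$\n$.
If this codimension is~$1$, then $\aaa'=\Ker\chi$, and $\n'$ is the kernel of a linear form on $\n/[\n,\n]=\bigoplus_{\alpha\in\Delta}\g_\alpha$ which is an eigenvector for~$\aaa'$.
Distinct simple roots have distinct restrictions to $\Ker\chi$, so this form is supported on a single~$\g_\alpha$.
In all cases $\vv'$ is $\aaa$-invariant, and we may take $\chi$ to be the trace of $\aaa$ on~$\vv'$.
Let $2\rho_\theta$ be the trace of $\aaa$ on $\uu_\theta$.
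There are two possibilities:
\begin{itemize}
\item[(I)] $\vv'=\uu_\theta$ and $\chi=2\rho_\theta$;
\item[(II)] $\vv'$ is obtained from $\uu_\theta$ by replacing $\g_\alpha$ with a hyperplane, for some $\alpha\in\theta$; then $\chi=2\rho_\theta-\alpha$, $\aaa'=\Ker\chi$, and \eqref{eq:dim} is an equality.
\end{itemize}

In case (II), the root $\alpha$ is orthogonal to $\Delta\smallsetminus\theta$.
Indeed, the image of $H'$ in the Levi quotient of $P_\theta$ is reductive and contains a maximal unipotent subgroup, so it contains all noncompact simple factors.
These preserve the image of $\vv'$ in $\uu_\theta/[\uu_\theta,\uu_\theta]$, and act trivially on the quotient line, whose weight is~$\alpha$.
In particular all neighbors of $\alpha$ in the Dynkin diagram belong to $\theta':=\theta\smallsetminus\{\alpha\}$, which is nonempty, and $\uu_{\theta'}\subset\vv'$.

\subsection{The group $\Lambda\cap V'$ is a lattice in $V'$}
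Suppose first that $\Lambda_0$ is cocompact in~$H_0$.
By a theorem of Mostow \cite[Ch.\,III]{Rag}, it meets the nilradical of $H_0$ in a lattice.
This nilradical is the product of $V'$ with a torus centralizing~$V'$.
Since $V'$ contains a horospherical group, the torus is trivial by~\eqref{eq:centr}.

Otherwise the second inequality in \eqref{eq:dim} is strict.
Then we are in case~(I), with $\n'=\n$ and $\aaa'=\Ker\chi$.
As $\chi$ involves all simple roots, none of them vanishes on~$\aaa'$.
So $\vv\supset[\aaa',\vv']$ contains $\g_\mu$ for all $\mu\in\theta$.
Since $\vv$ is an ideal of~$\n$, it equals $\uu_\theta=\vv'$.

This proves the proposition in case~(I).
It also proves it in case~(II) when $m_\alpha=1$, since then $2\alpha$ is not a root and $\vv'=\uu_{\theta'}$.

\subsection{Excluding the remaining case}
Assume that (II) holds with $m:=m_\alpha\geq2$.
Let $\z$ be the center of $\vv'$ and $\chi_\z$ the trace of $\aaa$ on~$\z$.
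The group $\Lambda$ normalizes a lattice of $\exp\z$, so $\chi_\z$ vanishes on $\aaa'=\Ker\chi$.
Therefore $\chi_\z$ is a positive multiple of~$\chi$.
Since $\alpha$ is orthogonal to $\Delta\smallsetminus\theta$,
\[ \langle\chi,\alpha^\vee\rangle=2m+4m_{2\alpha}-2>0. \]

Let $k=\langle\beta,\alpha^\vee\rangle$, and let $\mu$ be a weight of~$\z$.
By \eqref{eq:centr} applied to $\theta'$, we have $\mu\in\beta-\NN(\Delta\smallsetminus\theta')$, hence $\langle\mu,\alpha^\vee\rangle\in k-2\NN$.
As $\z$ commutes with a nonzero element of $\g_\alpha$, the representation theory of $\mathfrak{sl}_2$ gives $\langle\mu,\alpha^\vee\rangle\geq0$.
If $k=0$, we obtain $\langle\chi_\z,\alpha^\vee\rangle=0$, a contradiction.

So $k>0$.
Inspecting the irreducible root systems of rank $\geq3$, we find that $\alpha$ has a neighbor $\alpha'\in\theta$ of the same length, that $2\alpha$ and $2\alpha'$ are not roots, and that one of the following holds:
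\begin{itemize}
\item[(a)] $k=1$, the root system is reduced, and $\alpha,\alpha'$ are as long as~$\beta$;
\item[(b)] $k=2$, the type is $C_r$ or $BC_r$, and $(\alpha,\alpha',\beta)=(e_1-e_2,\,e_2-e_3,\,2e_1)$.
\end{itemize}
We have $m_{\alpha'}=m$ and $\langle2\rho_\theta,\alpha'^\vee\rangle\geq\langle2\rho_\Delta,\alpha'^\vee\rangle=2m$.
Thus
\[ \langle\chi,\alpha^\vee\rangle=2m-2<2m+1\leq\langle\chi,\alpha'^\vee\rangle. \]
To reach a contradiction, it suffices to show that $\langle\chi_\z,\alpha^\vee\rangle\geq\langle\chi_\z,\alpha'^\vee\rangle$.

In case~(a), every weight $\mu$ of $\z$ satisfies $\langle\mu,\alpha^\vee\rangle=1$.
In particular $\mu\neq\alpha'$, and so $\langle\mu,\alpha'^\vee\rangle\leq1$.
The inequality follows.

In case~(b), the only possible weights of $\z$ are $2e_1$, which has multiplicity $m_\beta$, and $e_1+e_2$, with some multiplicity~$b$.
So $\langle\chi_\z,\alpha^\vee\rangle=2m_\beta$ and $\langle\chi_\z,\alpha'^\vee\rangle=b$.
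By $\mathfrak{sl}_2$-theory, $[Z,\g_\alpha]=\g_\beta$ for every nonzero $Z\in\g_{e_1+e_2}$.
Bracketing with a fixed element of $\g_\alpha\smallsetminus\vv'$ therefore maps $\z\cap\g_{e_1+e_2}$ injectively into $\g_\beta$.
Hence $b\leq m_\beta$, and the inequality follows again.
\qed

\begin{thebibliography}{GKW}
\bibitem[Ag]{Agol} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.
\bibitem[AN]{AN} G. Avramidi, T. T. Nguyen Phan, \emph{Half dimensional collapse of ends of manifolds of nonpositive curvature}, arXiv:1608.02185.
\bibitem[BGS]{BGS} W. Ballmann, M. Gromov, V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.
\bibitem[BM]{BM} Y. Benoist, S. Miquel, \emph{Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020).
\bibitem[BO]{BO} J. Berndt, C. Olmos, \emph{On the index of symmetric spaces}, J. Reine Angew. Math. 737 (2018).
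\bibitem[BT]{BT} A. Borel, J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).
\bibitem[CG]{CG} D. Calegari, D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).
\bibitem[CZZ]{CZZ} R. Canary, T. Zhang, A. Zimmer, \emph{Patterson--Sullivan measures for relatively Anosov groups}, Math. Ann. 392 (2025).
\bibitem[CMW]{CMW} C. Connell, D. B. McReynolds, S. Wang, \emph{Homological dimension of discrete subgroups in higher rank simple Lie groups}, arXiv:2504.18923.
\bibitem[Da]{Dah} F. Dahmani, \emph{Classifying spaces and boundaries for relatively hyperbolic groups}, Proc. London Math. Soc. 86 (2003).
\bibitem[Ge]{Gel} T. Gelander, \emph{Volume versus rank of lattices}, J. Reine Angew. Math. 661 (2011).
\bibitem[GKW]{GKW} O. Guichard, F. Kassel, A. Wienhard, \emph{Tameness of Riemannian locally symmetric spaces arising from Anosov representations}, arXiv:1508.04759.
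\bibitem[Gu]{Gui} C. R. Guilbault, \emph{Products of open manifolds with $\RR$}, Fund. Math. 197 (2007).
\bibitem[KL1]{KL} M. Kapovich, B. Leeb, \emph{Finsler bordifications of symmetric and certain locally symmetric spaces}, Geom. Topol. 22 (2018).
\bibitem[KL2]{KL2} M. Kapovich, B. Leeb, \emph{Relativizing characterizations of Anosov subgroups, I}, arXiv:1807.00160.
\bibitem[KM]{KM} D. Kazhdan, G. Margulis, \emph{A proof of Selberg's hypothesis}, Mat. Sb. 75 (1968).
\bibitem[LY]{LY} E. Leuzinger, R. Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. 193 (2021).
\bibitem[Mo]{Mos} G. D. Mostow, \emph{Self-adjoint groups}, Ann. of Math. 62 (1955).
\bibitem[Oh]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).
\bibitem[Qu]{Qui} D. Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978).
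\bibitem[Ra]{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.
\bibitem[Si]{Sie} L. C. Siebenmann, \emph{The obstruction to finding a boundary for an open manifold of dimension greater than five}, thesis, Princeton, 1965.
\bibitem[Wa1]{Wald} F. Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. 108 (1978).
\bibitem[Wa2]{Wall} C. T. C. Wall, \emph{Finiteness conditions for CW complexes II}, Proc. Roy. Soc. London Ser. A 295 (1966).
\bibitem[We]{West} J. E. West, \emph{Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk}, Ann. of Math. 106 (1977).
\bibitem[ZZ]{ZZ} F. Zhu, A. Zimmer, \emph{Relatively Anosov representations via flows I: theory}, arXiv:2207.14737.
\end{thebibliography}

\end{document}
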